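\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\length}{\operatorname{length}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\bettideg}{\operatorname{\beta-deg}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Tate}{\widehat{\operatorname{H}}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bF}{\mathbf F}

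\begin{document}

\title[Exponential bounds for finite free complexes]{Exponential bounds for the rank and homology\\ of finite free complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct finite free complexes with nonzero homology of finite length and of rank less than $1.9331^d$ over local rings of large dimension $d$ and residual characteristic zero or large. Over any local ring of prime characteristic $p$ we show that such a complex has rank at least $p^{d/(p-1)}$. Parallel bounds hold for the homology of complexes over elementary abelian groups. We also prove that the Betti degree conjecture of Avramov and Buchweitz holds in complexity three and fails, in every characteristic, in each complexity above three.
\end{abstract}

\maketitle

\section{Introduction}

Iyengar and Walker~\cite{IW} disproved five conjectures on the size of free complexes. In this paper we return to three of them, with the aim of finding out how far, and in what range, they fail. Local rings are commutative and noetherian. For a complex $F$ we write $h(F)$ for the total length of its homology and, when $F$ is finite free, $\rank F$ for the sum of the ranks of its terms.

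\begin{conj}\label{conj:E}
Let $E=(\mathbb Z/p)^r$ and let $k$ be a field of characteristic $p$. Every finite free $kE$-complex $F$ with $\HH(F)\ne0$ has $h(F)\ge 2^r$.
\end{conj}

This is the algebraic form of Carlsson's conjecture. It is false for $p$ odd and $r\ge8$ by \cite[Corollary~3.2]{IW}, and VandeBogert~\cite{VB} has proved it for $p=2$. Theorem~\ref{thm:small} below gives complexes with $h(F)<1.9331^r$ for $p$ and $r$ large, while Theorem~\ref{thm:group} shows that $h(F)\ge p^{r/(p-1)}$ always. For chains on finite free simplicial $E$-sets the latter bound is announced in \cite{VB}, as joint work with Walker. For arbitrary complexes and odd $p$, the earlier lower bounds known to us are linear in $r$.

\begin{conj}\label{conj:R}
Over a local ring of dimension $d$, every finite free complex $F$ with $0<h(F)<\infty$ has $\rank F\ge2^d$.
\end{conj}

The counterexamples in \cite{IW} occur for $d\ge8$ and residual characteristic other than two. In characteristic two the conjecture is known for regular rings~\cite{VB}, and there are results on short complexes over other rings~\cite{VW}. Theorem~\ref{thm:lower} proves it for all local rings of characteristic two. That theorem also bears on the following question from \cite[\S4]{IW}.

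\begin{question}\label{q}
Is there an $a>1$ with $\rank F\ge a^{\dim R}$ for all regular local rings $R$ and all finite free $R$-complexes $F$ with $0<h(F)<\infty$?
\end{question}

We show that $\rank F\ge p^{\dim R/(p-1)}$ over every local ring of characteristic $p$, so the answer is yes in each positive characteristic. In the other direction, Theorem~\ref{thm:small} lowers the bound $a<1.9605$ of \cite{IW} to $a<1.9331$. We do not settle Question~\ref{q} in characteristic zero. There we obtain an exponential lower bound only for a class of graded complexes; see Proposition~\ref{prp:graded}.

The last conjecture is about a finitely generated module $M$ of infinite projective dimension over a complete intersection. Its \emph{complexity} $c$ and its \emph{Betti degree} are defined by the asymptotic formula
\[
\beta_i(M)\sim\frac{\bettideg M}{2^{c-1}(c-1)!}\,i^{c-1}.
\]

\begin{conj}[{\cite[Conjecture~7.5]{AB}}]\label{conj:B}
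One has $\bettideg M\ge2^{c-1}$.
\end{conj}

This holds for $c\le2$ by \cite[Remark~7.5.1]{AB}, and \cite[\S4]{IW} has counterexamples for $c\ge8$ in residual characteristic other than two. Theorem~\ref{thm:betti} determines the exact range: the conjecture is true for $c\le3$, and false for every $c\ge4$ in every characteristic. In characteristic zero the Betti degree can be as small as $3^{c/2+o(c)}$.

The examples in \cite{IW} come from one quadric in an exterior algebra, that is, from a Heisenberg Lie algebra. We use the entries of a product of two matrices instead, and compute with Kostant's theorem, as was done for related Lie algebras in \cite{GKT,Sam}. Our lower bounds in characteristic $p$ build on VandeBogert's idea of applying the Tate construction to a tensor power.

\section{Products of matrices in exterior algebras}\label{sec:kostant}

Let $\Lambda$ be the exterior algebra over $\mathbb Z$ on $e_1,\dots,e_d$, and let $w_1,\dots,w_m\in\Lambda^2$. Form the exterior algebra $C$ on the $e_i$ and on new generators $Z_1,\dots,Z_m$, with the derivation $\partial$ given by $\partial e_i=0$ and $\partial Z_j=w_j$. We call $C$ a \emph{quadratic Koszul complex on $d$ variables}.

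For positive integers $a,b$, let $C(a,b)$ be the one on $2ab$ variables $X_{il},Y_{lj}$ with
\[
\partial Z_{ij}=\sum_{l=1}^bX_{il}Y_{lj}\qquad(1\le i,j\le a),
\]
and set $T(a,b)=\rank_{\mathbb Q}\HH(C(a,b)\otimes\mathbb Q)$.

\begin{proposition}\label{prp:T}
Set $\gamma=13^{169/72}\,2^{-50/9}\,3^{-11/8}=1.93304\ldots$. As $a\to\infty$ one has
\[
T(a,6a)\le\gamma^{12a^2+o(a^2)}\qquad\text{and}\qquad T(a,a)\le3^{3a^2/2+o(a^2)}.
\]
\end{proposition}

For a finite set $S$ of real numbers put $\Delta(S)=\prod_{x<y}(y-x)$, the product being over pairs in $S$. Write $\Delta_n=\Delta(\{0,\dots,n-1\})=\prod_{j<n}j!$ and $\eta(x)=-x\log x-(1-x)\log(1-x)$.

\begin{lemma}\label{lem:vdm}
If $S\subset[0,M]$ has $s\le M/2$ elements, then
\[
\Delta(S)\prod_{y\in S}e^{M\eta(y/M)/2}\le s^{s/2}\prod_{j=0}^{s-1}j!\,2^{M/2-j}e^{M\eta(j/M)/2}.
\]
\end{lemma}

\begin{proof}
Define the Krawtchouk polynomials by $(1+z)^y(1-z)^{M-y}=\sum_jq_j(y)z^j$. Then $q_j$ has degree $j$ and leading coefficient $2^j/j!$. On the circle $|z|=\rho<1$ one has $|1+z|^2+|1-z|^2=2(1+\rho^2)$, so for $y\in[0,M]$ the weighted AM--GM inequality gives
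\[
|1+z|^{2y}|1-z|^{2(M-y)}\le2^M(1+\rho^2)^Me^{-M\eta(y/M)}.
\]
For $0<j<M/2$, Cauchy's estimate with $\rho^2=j/(M-j)$ yields
\[
|q_j(y)|^2e^{M\eta(y/M)}\le2^Me^{M\eta(j/M)},
\]
and this is clear for $j=0$. Since $\Delta(S)=|\det(j!\,2^{-j}q_j(y))_{j<s,\,y\in S}|$, Hadamard's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:T}]
Assume $a\le b$, and set $n=2a+b$ and $s=2a$. Up to the sign of $\partial$, the complex $C(a,b)$ is the Chevalley--Eilenberg complex of the nilradical of the parabolic subalgebra of $\mathfrak{gl}_n$ with blocks of sizes $a,b,a$. By Kostant's theorem~\cite[Theorem~5.14]{Ko}, its cohomology in characteristic zero is a sum of irreducible representations of the Levi factor. There is one for each ordered partition $\{0,\dots,n-1\}=I\sqcup J\sqcup I'$ with parts of sizes $a,b,a$, and the three parts list the coordinates of the $\rho$-shifted highest weight. Weyl's dimension formula gives
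\[
T(a,b)=\frac1{\Delta_a^2\Delta_b}\sum\Delta(I)\Delta(J)\Delta(I').
\]
The sum has at most $3^n$ terms. Fix one of them and put $S=I\cup I'$.

Let $\Pi$ be the product of the numbers $|x-y|$ with $x\in I$ and $y\in I'$. The Cauchy matrix $(1/(x-y))$ has determinant $\pm\Delta(I)\Delta(I')/\Pi$, and its rows have norm at most $\pi/\sqrt3<2$. Hence $\Delta(I)\Delta(I')\le2^a\Pi$. As $\Delta(S)=\Delta(I)\Delta(I')\Pi$, we get
\[
\Delta(I)\Delta(I')\le2^{a/2}\Delta(S)^{1/2}.
\]
Since $J$ is the complement of $S$, and $\binom{n-1}x\le e^{n\eta(x/n)}$, we also have
\[
\Delta(J)=\frac{\Delta_n\Delta(S)}{\prod_{x\in S}x!\,(n-1-x)!}\le\frac{\Delta_n\Delta(S)}{(n-1)!^s}\prod_{x\in S}e^{n\eta(x/n)}.
\]
Apply Lemma~\ref{lem:vdm} to the set $\frac43S$ with $M=\frac43n$, and raise the result to the power $3/2$. Together with the last two displays, this gives
\[
T(a,b)\le e^{O(n\log n)}\frac{\Delta_n\Delta_s^{3/2}}{\Delta_a^2\Delta_b\,(n-1)!^s}\Big(\frac38\Big)^{3s^2/4}2^{ns}\exp\Big(n\sum_{j<s}\eta(j/M)\Big).
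\]
Now substitute
\begin{gather*}
\log\Delta_m=\tfrac12m^2(\log m-\tfrac32)+O(m\log m),\\
\int_0^x\eta=\tfrac12\big(x-x^2\log x+(1-x)^2\log(1-x)\big).
\end{gather*}
The terms in $n^2\log n$ cancel. With $v=s/n$, what remains is the bound $\log T(a,b)\le n^2f(v)+O(n\log n)$, where
\[
f(v)=v\log2+\frac{v^2}8\log\frac{27v}{1024}-\frac{(1-v)^2}2\log(1-v)+\frac{(4-3v)^2}{24}\log\Big(1-\frac{3v}4\Big).
\]
Finally, $f(1/4)=\frac3{16}\log\gamma$ and $f(2/3)=\frac16\log3$.
\end{proof}

\begin{corollary}\label{cor:C}
There exist $d_0$ and $p_0$ with the following property. For each $d\ge d_0$ there is a quadratic Koszul complex $C$ on $d$ variables such that $h(C\otimes k)<1.9331^d$ for all fields $k$ with $\chr k=0$ or $\chr k>p_0$.
\end{corollary}

\begin{proof}
Fix $\gamma'$ with $\gamma<\gamma'<1.9331$ and then $a$ with $T(a,6a)\le\gamma'^{\,12a^2}$. Let $p_0$ exceed the torsion primes of $\HH(C(a,6a))$. Take for $C$ the tensor product of $\lfloor d/12a^2\rfloor$ copies of $C(a,6a)$ and an exterior algebra on the remaining variables. Then $h(C\otimes k)\le2^{12a^2}\gamma'^{\,d}$.
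\end{proof}

\begin{remark}
The constant is close to the best that any choice of quadrics can give. Assign weight $1$ to the $e_i$ and weight $2$ to the $Z_j$. The graded Euler characteristic of $C$, with signs given by the degree in the $Z_j$, is $(1+t)^d(1-t^2)^m$. Evaluating it at $t=e^{i\pi/6}$ shows that $h(C\otimes k)\ge(2\cos\frac\pi{12})^d>1.9318^d$.
\end{remark}

\section{Complexes of small rank and small homology}

In this section we transfer Corollary~\ref{cor:C} to local rings. The numbers $d_0$ and $p_0$ are as in that result.

\begin{theorem}\label{thm:small}
Let $(R,\fm,k)$ be a local ring with $\chr k=0$ or $\chr k>p_0$.
\begin{enumerate}
\item If $d=\dim R\ge d_0$, there is a finite free $R$-complex $F$ with $0<h(F)<\infty$ and $\rank F<1.9331^d$.
\item If $R$ is a complete intersection of codimension $r\ge d_0$, there is a finite free $R$-complex $F$ with $0<h(F)<1.9331^r$.
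\end{enumerate}
In particular, \textup{(2)} applies to $k[(\mathbb Z/p)^r]$ when $\chr k=p>p_0$.
\end{theorem}

\begin{proof}
(1) Take $C$ from Corollary~\ref{cor:C}, with all generators in upper degree one, and let $x_1,\dots,x_d$ be a system of parameters for $R$. Since the $e_i$ are cycles, $\partial+\sum x_ie_i$ is a differential on $G=R\otimes C$. Filter $G$ by the degree in the $Z_j$. The subquotients are sums of shifts of the Koszul complex on $x_1,\dots,x_d$, so $h(G)$ is finite. Moreover $G\otimes_Rk=C\otimes k$, which has nonzero homology. Splitting off contractible summands from $G$ leaves a nonzero minimal complex $F$ of rank $h(C\otimes k)$.

(2) Take $C$ on $r$ variables. Let $K$ be the Koszul complex on a minimal generating set of $\fm$. The algebra $\HH(K)$ is the exterior algebra on the $r$-dimensional space $\HH_1(K)$; see \cite[\S2.3]{BH}. Choose cycles $z_1,\dots,z_r$ representing a basis of that space. Let $F$ be obtained from $K$ by adjoining exterior variables $Z_j$ of lower degree three, with $\partial Z_j=w_j(z_1,\dots,z_r)$. This is a finite free complex with $\HH_0(F)=k$. The spectral sequence of the filtration by degree in the $Z_j$ has first page $C\otimes k$, so $h(F)\le h(C\otimes k)$.
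\end{proof}

\begin{remark}
The construction in (1) also works over $k[t_1,\dots,t_d]$ with $t_i$ of upper degree two, if the $e_i$ and $Z_j$ are given upper degrees $-1$ and $-3$. It yields semifree DG modules of rank less than $1.9331^d$ with nonzero finite dimensional homology.
\end{remark}

\section{Lower bounds on rank and homology}

In this section we show that exponential growth cannot be avoided in positive characteristic. Filtering a finite free $R$-complex $F$ by its terms gives, for every $R$-complex $X$,
\begin{equation}\label{eq:tensor}
h(F\otimes_RX)\le\rank F\cdot h(X).
\end{equation}

Let $k$ be a field of characteristic $p$ and let $C_p=\langle\sigma\rangle$ be cyclic of order $p$. For a bounded complex $X$ of $kC_p$-modules, write $\Tate(X)$ for the sum of its Tate hypercohomology groups in degrees $0$ and $1$. This functor inverts quasi-isomorphisms, vanishes on bounded complexes of free modules, and takes short exact sequences to periodic long exact sequences. The group acts on $p$th tensor powers of complexes by cyclic permutation, with the usual signs. We use three standard facts; compare \cite{VB} for $p=2$.

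\begin{enumerate}
\item[(T1)] One has $\rank_k\Tate(X)\le2h(X)$. Indeed, each Tate group of a module is a subquotient of that module, and $X$ is built from its homology.
\item[(T2)] For a bounded complex $V$ of vector spaces, $\Tate(V^{\otimes p})$ is naturally the sum of two copies of the Frobenius twist of $\HH(V)$. Indeed, one may replace $V$ by $\HH(V)$. Given a homogeneous basis, $V^{\otimes p}$ is then the sum of a free module and the trivial module spanned by the $p$th powers of the basis vectors, and $v\mapsto v^{\otimes p}$ induces the isomorphism.
\item[(T3)] A degreewise split exact sequence $0\to X'\to X\to X''\to0$ induces a natural long exact sequence for $\Tate((-)^{\otimes p})$, whether tensor products are taken over $k$ or over a commutative $k$-algebra. Indeed, filter $X^{\otimes p}$ by the number of factors in $X'$. The outer subquotients are $X'^{\otimes p}$ and $X''^{\otimes p}$, and the others are induced from the trivial subgroup.
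\end{enumerate}

\begin{theorem}\label{thm:lower}
Let $R$ be a local ring of dimension $d$ and prime characteristic $p$. If $F$ is a finite free $R$-complex with $0<h(F)<\infty$, then
\[
\rank F\ge p^{d/(p-1)}.
\]
Thus Conjecture~\ref{conj:R} holds for all local rings of characteristic two.
\end{theorem}

\begin{proof}
We may assume that $d\ge1$ and that $F$ is minimal. Complete $R$, extend its residue field, and pass to the quotient by a prime of dimension $d$. The hypotheses on $F$ are preserved, so we may assume that $R$ is a complete domain with a perfect coefficient field $k$. Then $R$ is finite over its subring $R^p$ of $p$th powers, of rank $m=p^d$. Choose $r_1,\dots,r_m\in R$ linearly independent over $R^p$, and a nonzero $s\in\fm$ with $s^pR\subseteq\sum r_iR^p$.

For a finite free $R$-complex $X$, let $\pi\colon X^{\otimes_kp}\to X^{\otimes_Rp}$ be the canonical map. Consider the $C_p$-equivariant chain map
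\[
\theta_X\colon(X^{\otimes_kp})^{\oplus m}\longrightarrow X^{\otimes_Rp},\qquad(\alpha_i)\longmapsto\sum r_i\pi(\alpha_i),
\]
and set $\Phi(X)=\Tate(\operatorname{cone}\theta_X)$. This is a functor of $X$, and the argument for (T3) applies to it.

Suppose $X=R^b$ is concentrated in one degree. By the description in (T2), $\Tate(\theta_X)$ is a sum of $2b$ copies of the inclusion $\bigoplus r_iR^p\subseteq R$. Hence $\Phi(X)$ is its cokernel, on which $\Phi(s\cdot\mathrm{id}_X)$ acts as $s^p$, that is, as zero. By induction, $\Phi(s^L\cdot\mathrm{id}_X)=0$ whenever $X$ has at most $L$ nonzero terms.

The kernel of $\Tate(\theta_X)$ is the image of the connecting map from $\Phi(X)$, so it too is killed by the map induced by $s^L$. When $h(X)$ is finite, (T2) therefore gives
\[
\rank_k\Ker\Tate(\theta_X)\le2m\length(0:_{\HH(X)}s^L)\le2m\,h(X/s^LX).
\]
The source of $\Tate(\theta_X)$ has dimension $2m\,h(X)$. Using (T1) and \eqref{eq:tensor} we obtain
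\begin{equation}\label{eq:key}
(\rank X)^{p-1}h(X)\ge h(X^{\otimes_Rp})\ge p^d\big(h(X)-h(X/s^LX)\big).
\end{equation}

For $q$ a power of $p$, let $X_q$ be the base change of $F$ along the $q$th power map. It has the same terms as $F$, so $L$ can be chosen independently of $q$, and $h(X_q)$ is finite. By \eqref{eq:key} it suffices to prove that $h(X_q/s^LX_q)/h(X_q)\to0$.

The differential of $X_q$ has entries in $\fm^q$, so $h(X_q)\ge\length(R/\fm^q)$, which grows like $q^d$. The ring $S=R/s^LR$ has dimension $d-1$. The endomorphism complex of $F\otimes_RS$ has homology of finite length, so there is a system of parameters $g_1,\dots,g_{d-1}$ of $S$ whose members act null-homotopically on $F\otimes_RS$. By base change, each $g_i^q$ acts null-homotopically on $X_q\otimes_RS$. Thus $X_q\otimes_RS$ is a summand of its tensor product with the Koszul complex $K(g_1^q,\dots,g_{d-1}^q;S)$. In the derived category that Koszul complex is an iterated extension of $q^{d-1}$ copies of $K(g_1,\dots,g_{d-1};S)$. Now \eqref{eq:tensor} gives $h(X_q/s^LX_q)=O(q^{d-1})$.
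\end{proof}

\begin{remark}
If $R$ is any local ring of residual characteristic $p$, applying the theorem to $R/pR$ gives $\rank F\ge p^{(d-1)/(p-1)}$.
\end{remark}

\begin{theorem}\label{thm:group}
Let $E=(\mathbb Z/p)^r$ and let $k$ be a field of characteristic $p$. If $F$ is a finite free $kE$-complex with $\HH(F)\ne0$, then $h(F)\ge p^{r/(p-1)}$.
\end{theorem}

\begin{proof}
Tensor products are over $k$. Let $u\in\HH^2(C_p;k)$ and $t_1,\dots,t_r\in\HH^2(E;k)$ be the Bocksteins of the coordinate functions. For a finite free $kE$-complex $X$, the group $\Gamma=E\times C_p$ acts on $X^{\otimes p}$, with $E$ acting diagonally. As $X^{\otimes p}$ is free over $kE$, the space
\[
D(X):=\Tate\big((X^{\otimes p})^E\big)
\]
is the part of $\HH^*(\Gamma;X^{\otimes p})[u^{-1}]$ in degrees $0$ and $1$. It is finite dimensional and carries the commuting operators $t_i/u$. For $g=(g_1,\dots,g_r)\in E$, let $D_g(X)$ be their generalized eigenspace for the eigenvalues $g_i$. The inclusion $(X^E)^{\otimes p}\subseteq(X^{\otimes p})^E$, followed by projection, defines a natural map
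\[
\iota_g\colon\Tate\big((X^E)^{\otimes p}\big)\longrightarrow D_g(X).
\]
We claim that $\iota_g$ is bijective.

For $X=kE$, the module $X^{\otimes p}$ is the permutation module on $E^p$. For each $g$ there is exactly one $\Gamma$-orbit with stabilizer $\Gamma_g=\langle(g,\sigma)\rangle$, and the other orbits are free. The class $t_i$ restricts to $g_iu$ on $\Gamma_g$. By Shapiro's lemma $D_g(X)=\Tate(\Gamma_g;k)$, and $\iota_g$ is induced by the isomorphism $\Gamma_g\to C_p$.

The claim follows for $X=kE\otimes V$ in a single degree, since $V^{\otimes p}$ is a sum of trivial and free $kC_p$-modules, and the free ones contribute to neither side. In the filtration of (T3) the inner subquotients are induced from $E$ to $\Gamma$, so they vanish on inverting $u$. Hence both sides have long exact sequences, and the five lemma proves the claim in general.

By (T2) we get $\rank_kD(F)\ge2p^rh(F^E)$. On the other hand, the functor $Y\mapsto(F\otimes Y)^E$ is exact, and $k$ is the only simple $kE$-module, so $h((F\otimes Y)^E)\le h(Y)\,h(F^E)$ for bounded complexes $Y$. Taking $Y=F^{\otimes(p-1)}$ and using (T1) gives
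\[
p^r\,h(F^E)\le h(F)^{p-1}h(F^E).
\]
Finally $h(F^E)\neq0$, as it is the rank of the minimal model of $F$.
\end{proof}

The next result is valid in characteristic zero. Its proof combines Walker's use of the second Adams operation~\cite{Wa} with Parseval's identity.

\begin{proposition}\label{prp:graded}
Let $R=k[x_1,\dots,x_d]$ be standard graded, with $\chr k\ne2$, and let $F$ be a finite complex of graded free modules with $0<h(F)<\infty$. If no internal degree occurs in both the even and the odd homology of $F$, then $\rank F\ge\frac12\,3^{d/2}$.
\end{proposition}

\begin{proof}
Set $N=\rank F$, and let $P(t)$ be the alternating sum of the Hilbert series of the modules $\HH_i(F)$. Write $\|\cdot\|$ for the $L^2$ norm on the unit circle. By hypothesis, the Hilbert series of $\HH(F)$ has norm $\|P\|\ge1$. The polynomial $Q(t)=P(t)(1-t)^d$ is a signed sum of $N$ monomials, so $\|Q\|\le N\|P\|$.

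The graded Euler characteristics of the two eigenspaces of the transposition on $F\otimes_RF$ differ by $Q(t^2)/(1-t)^d=P(t^2)(1+t)^d$. The Hilbert series of $\HH(F\otimes_RF)$ is bounded coefficientwise by a sum of $N$ shifts of that of $\HH(F)$. Hence $\|P(t^2)(1+t)^d\|\le N\|P\|$. The same holds with $1-t$ in place of $1+t$, so
\[
2N^2\|P\|^2\ge\int_{|t|=1}|P(t^2)|^2\Big(\tfrac12|1+t|^{2d}+\tfrac12|1-t|^{2d}+|1-t^2|^{2d}\Big).
\]
Since $|1+t|^2+|1-t|^2=4$, either one of these two numbers is at least $3$ or their product is. The right-hand side is thus at least $\frac12\,3^d\|P\|^2$.
\end{proof}

The hypothesis holds for the graded form of the complex $G$ in the proof of Theorem~\ref{thm:small}(1): the part of degree $j$ in the $Z$'s contributes homology in just one internal degree, and this degree determines $j$.

\section{Betti degrees of modules}

In this section we determine the complexities in which Conjecture~\ref{conj:B} holds.

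\begin{theorem}\label{thm:betti}
Let $k$ be a field.
\begin{enumerate}
\item Every finitely generated module $M$ of complexity $3$ over a complete intersection has $\bettideg M\ge4$.
\item For $c\ge4$, the ring $k[x_1,\dots,x_c]/(x_1^5,x_2^5,x_3^5,x_4^3,\dots,x_c^3)$ has a finitely generated module of complexity $c$ and Betti degree $3\cdot2^{c-3}<2^{c-1}$.
\item If $\chr k=0$ and $n$ is large in terms of $c$, the ring $k[x_1,\dots,x_c]/(x_1^n,\dots,x_c^n)$ has a finitely generated module of complexity $c$ and Betti degree at most $3^{c/2+o(c)}$.
\end{enumerate}
\end{theorem}

The proof uses the known dictionary between modules and matrix factorizations~\cite{Ei,BW}. A \emph{factorization} of $W$ of size $b$ is a pair of $b\times b$ matrices with $\varphi\psi=\psi\varphi=W\cdot\mathrm{id}$. Over a local ring it is the sum of a \emph{reduced} factorization, one with no unit entries, and copies of $(1,W)$ and $(W,1)$. If $W$ has a reduced factorization of size $b$ and $g,g'$ are non-units, then $W+gg'$ has one of size $2b$, namely
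\begin{equation}\label{eq:double}
\begin{pmatrix}\varphi&g\\-g'&\psi\end{pmatrix},\qquad\begin{pmatrix}\psi&-g\\g'&\varphi\end{pmatrix}.
\end{equation}

Let $(Q,\fn,k)$ be a local ring, $f_1,\dots,f_c\in\fn$ a regular sequence, and $R=Q/(f)$. Set $P=Q[\chi_1,\dots,\chi_c]$, with $\chi_i$ of upper degree two, and $W=\sum\chi_if_i$. Let $Q'$ be the localization of $Q[\tau_1,\dots,\tau_{c-1}]$ at the extension of $\fn$. Put $\tau_c=1$ and $W'=\sum\tau_if_i$.

A \emph{graded factorization} of $W$ is a finite graded free $P$-module $\bF$ with an endomorphism $D$ of degree one such that $D^2=W$. Substituting $\tau_i$ for $\chi_i$ gives a factorization of $W'$ over $Q'$; let $b(\bF)$ be the size of its reduced part. The even and odd parts of $\HH(\bF\otimes_Qk)$ then both have rank $b(\bF)$ over $k[\chi]$. Suppose that $\Ext_R(M,k)$ agrees in high degrees with a shift of $\HH(\bF\otimes_Qk)$. Then $M$ has complexity $c$ if and only if $b(\bF)>0$, and in that case $\bettideg M=b(\bF)$.

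\begin{lemma}\label{lem:realize}
Assume that $Q$ is regular of dimension $c$. If $W'$ has a reduced factorization $(\varphi,\psi)$ of size $b>0$ over $Q'$, then $R$ has a finitely generated module of complexity $c$ and Betti degree $b$.
\end{lemma}

\begin{proof}
Clearing denominators in $\varphi$ and homogenizing gives a finitely generated graded $P/(W)$-module, in even degrees, that specializes to $\Coker\varphi$. As $P$ has finite global dimension, a high even syzygy of this module has projective dimension at most one over $P$. It is therefore the cokernel of the map $\bF^{\mathrm{odd}}\to\bF^{\mathrm{even}}$ in a graded factorization. Specialization is exact on graded modules, and $\Coker\varphi$ has a resolution of period two. So this syzygy specializes to the sum of $\Coker\varphi$ and a free module, and $b(\bF)=b$.

Consider the complex $G=\bF\otimes_QR$, each term of which is finite free over $R$. The complex $\bF/W\bF$ is exact. After inverting $\chi_i$, the complex $G$ is its reduction modulo the regular sequence $(f_j)_{j\ne i}$, and so is exact too. Hence the finitely generated $R[\chi]$-module $\HH(G)$ is killed by a power of $(\chi)$, and it vanishes in high degrees. Since $R$ is self-injective, for $l\gg0$ the dual of $G^{\ge l}$ is a free resolution of a module $M$. For $i\ge1$ one has $\Ext_R^i(M,k)=\HH^{l+i}(\bF\otimes_Qk)$.
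\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:betti}]
(1) By \cite[Theorem~3.6]{Av}, after completing and extending the residue field we may assume that $R=Q/(f_1,f_2,f_3)$ as above, and that $M$ has a finite free resolution $F$ over $Q$. A system of higher homotopies on $F$ gives a graded factorization $\bF=F^*\otimes_QP$, with $D$ equal to the differential of $F^*$ modulo $(\chi)$ and with $\Ext_R(M,k)=\HH(\bF\otimes_Qk)$; see \cite[\S7]{Ei}. Let $(\varphi,\psi)$ be the associated reduced factorization over $Q'$. Its size is $b=\bettideg M>0$.

Set $U=\Spec Q\setminus V(f)$. The part $Y$ of $\Spec P/(W)$ lying over $U$ is the total space of a vector bundle on $U$. Differentiating $D^2=W$ with respect to $\chi_i$ shows that $f_i$ is null-homotopic on $\bF/W\bF$. Thus the cokernel $N$ of either half of $D$ is locally free on $Y$. Its determinant is a graded line bundle, and so is pulled back from the zero section $U$. On $U$, the module $N$ restricts to a sum of cokernels of differentials of $F^*$, which is there a bounded exact complex of free modules. These cokernels have trivial determinants. Hence $\det N$ is trivial on $Y$.

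Now set $S=Q'/(W')$ and $V=\Spec S\setminus V(f)$. By the previous paragraph, $\Coker\varphi$ and $\Coker\psi$ are vector bundles with trivial determinant on $V$. The ideal $(f)S$ is generated by the $S$-regular sequence $f_1,f_2$. Consequently $S=\Gamma(V,\mathcal O)$, and $V$ is connected because $S$ is local. Both cokernels are second syzygies, so each equals its module of sections over $V$.

In particular neither has rank zero on $V$. If $\Coker\varphi$ had rank one, it would be trivial on $V$ and hence isomorphic to $S$. Then $b=1$ and $\psi$ would be a unit, a contradiction. The same goes for $\Coker\psi$. Both ranks are thus at least two, and the exact sequence $0\to\Coker\psi\to S^b\to\Coker\varphi\to0$ gives $b\ge4$.

(2) Take $Q=k[x_1,\dots,x_c]_{(x)}$, so that $Q'=k(\tau)[x_1,\dots,x_c]_{(x)}$. Set $\lambda=\tau_1\tau_2\tau_3/\tau_4$ and
\[
A=\begin{pmatrix}\lambda\tau_1x_1^3&x_3&-x_2\\-x_3&\lambda\tau_2x_2^3&x_1\\x_2&-x_1&\lambda\tau_3x_3^3\end{pmatrix}.
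\]
The pair $(A,\lambda^{-1}\operatorname{adj}A)$ is a reduced factorization of size three of
\[
g=\lambda^{-1}\det A=\tau_1x_1^5+\tau_2x_2^5+\tau_3x_3^5+\tau_4(\lambda x_1x_2x_3)^3.
\]
We have
\[
W'=g+\tau_4\big(x_4^3-(\lambda x_1x_2x_3)^3\big)+\sum_{i=5}^c\tau_ix_i^3,
\]
and each of the $c-3$ summands after $g$ is a product of two non-units. Now apply \eqref{eq:double} $c-3$ times, and then Lemma~\ref{lem:realize}.

(3) Let $a$ be the largest integer with $e:=3a^2\le c$; we may assume $a\ge1$. On $C(a,a)$, let $\varepsilon_1,\dots,\varepsilon_e$ be the multiplications by the $X_{il}$ and $Y_{lj}$ together with the contractions $\partial/\partial Z_{ij}$. They generate an exterior algebra, and $\partial$ is a cubic form in them. So $D=\partial+\sum x_i\varepsilon_i$ is an odd operator of square zero on the $\mathbb Z/2$-graded module $C(a,a)\otimes k(\tau)[[x_1,\dots,x_e]]$.

Let $\mathcal E$ be the endomorphism algebra of this module, with differential $\delta=[D,-]$, and write $\fm=(x_1,\dots,x_e)$. If $\varepsilon_i^*$ is the contraction or multiplication dual to $\varepsilon_i$, then $\delta\varepsilon_i^*=x_i+\nu_i$, where $\nu_i$ is a quadric in the $\varepsilon$'s. Since $\nu_i$ is a nilpotent cycle, a power of $x_i$ is a boundary. Hence $\HH(\mathcal E)$ has finite length. By the Artin--Rees lemma there is an $L\ge1$ such that, for $j\ge L$, every cycle in $\fm^j\mathcal E$ lies in $\delta(\fm^{j-L}\mathcal E)$.

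Let $n\ge4L$ and $W''=\sum_{i\le e}\tau_ix_i^n$. We deform $D$ to a factorization of $W''$. Suppose that $D_1$ is odd, that $D_1-D\in\fm^{3L}\mathcal E$, and that $\omega=D_1^2-W''$ lies in $\fm^j\mathcal E$ with $j\ge4L$. These conditions hold for $D_1=D$. From $[D_1,\omega]=0$ we get $\delta\omega\in\fm^{j+3L}\mathcal E$, so $\delta\omega=\delta\omega'$ with $\omega'\in\fm^{j+2L}\mathcal E$ even. Then $\omega-\omega'=\delta\xi$ with $\xi\in\fm^{j-L}\mathcal E$ odd, and
\[
(D_1-\xi)^2-W''=\omega'-[D_1-D,\xi]+\xi^2\in\fm^{j+2L}\mathcal E.
\]
Iterating produces a factorization of $W''$ congruent to $\partial$ modulo $\fm$. Its reduced part has size $T(a,a)/2$. By \eqref{eq:double} we obtain a reduced factorization $X$ of $W'$ over the completion of $Q'$, of size $2^{c-e-1}T(a,a)$.

The hypersurface $Q'/(W')$ has an isolated singularity. So completion is fully faithful on homotopy categories of factorizations, and every factorization over the completion is a summand of one in the image; see \cite[Proposition~A.1]{KMV}. In particular $X\oplus\Sigma X$, being the cone of an idempotent endomorphism of an object in the image, is itself in the image. Thus $W'$ has a reduced factorization over $Q'$ of size $2^{c-e}T(a,a)$. As $c-e=O(\sqrt c)$, Proposition~\ref{prp:T} and Lemma~\ref{lem:realize} complete the proof.
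\end{proof}

\begin{remark}
The idea that multiplication by a cubic form on an exterior algebra on $c$ generators can have homology of size about $3^{c/2}$ is familiar from supersymmetric SYK models~\cite{FGMS}.
\end{remark}

\begin{remark}
Let $a_p$ be the infimum of $(\rank F)^{1/\dim R}$, taken over regular local rings $R$ of characteristic $p$ and positive dimension, and over complexes $F$ as in Question~\ref{q}. Then $a_2=2$ by \cite{VB}, and our results give
\[
a_p\ge p^{1/(p-1)}\ \text{ for all primes }p,\qquad a_p<1.9331\ \text{ for }p=0\text{ and }p>p_0.
\]
The lower bound tends to $1$ with $p$, so it says nothing about $a_0$. By Proposition~\ref{prp:graded}, graded examples with $a_0=1$ would need even and odd homology in a common internal degree. Whether $a_0>1$ remains open.
\end{remark}

\end{document}
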